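\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asu}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rW}{\mathrm{W}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\Hs}{\mathrm{H}_{\mathrm{s}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
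\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\tilde{u}}
\newcommand{\qin}{q_{\mathrm{in}}}
\newcommand{\uin}{u_{\mathrm{in}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[The critical exponent for collisions]{The critical growth exponent for collisions of rigid bodies in shear-thickening fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider finitely many smooth rigid bodies moving in a three-dimensional incompressible fluid of power-law type with no-slip conditions. Collisions are known to be impossible if the growth exponent satisfies $p\ge 4$. Using planar linkages of high order and a topological shooting argument, we show that this bound is sharp: for every $2\le p<4$, including the Smagorinsky exponent $p=3$, smooth bodies can collide in finite time without any external force.
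\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Whether rigid bodies immersed in a viscous incompressible fluid can touch each other in finite time is one of the basic questions of fluid-structure interaction. It arises already in the existence theory, see e.g.\ Desjardins and Esteban \cite{DE}, San Mart\'in, Starovoitov and Tucsnak \cite{SST} and Feireisl \cite{Fei}. For Newtonian fluids with no-slip conditions, Hillairet \cite{Hil} and Hillairet and Takahashi \cite{HT09} proved that a disk or a ball never reaches a flat wall. Contact becomes possible for less regular boundaries or in the presence of slip, as shown by G\'erard-Varet and Hillairet \cite{GH} and by G\'erard-Varet, Hillairet and Wang \cite{GHW}. Hillairet and Takahashi \cite{HT10} also discovered a collision of smooth no-slip boundaries: a ball falling under gravity in a suitable symmetric cavity makes grazing contact with the wall. An overview is given in the survey of Oschmann \cite{Osc}.

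In a shear-thickening fluid, the viscous stress grows like $|Du|^{p-1}$ with $p>2$, so that a thin fluid layer offers much more resistance. By an estimate of Starovoitov \cite{Sta}, a solenoidal velocity field of finite energy in $\rL^p(0,T;\rW^{1,p})$ cannot bring smooth bodies in $\R^3$ into contact if $p\ge4$. On this basis, Feireisl, Hillairet and Ne\v{c}asov\'a \cite{FHN} constructed global, collision-free weak solutions for any number of smooth bodies and $p\ge4$. Local strong solutions for a body in a generalized Newtonian fluid are due to Geissert, G\"otze and Hieber \cite{GGH}.

Starovoitov's estimate does not use the balance of momentum. It therefore leaves open whether the exponent $4$ is also the threshold for the actual motion. Colliding vector fields can be written down and turned into solutions by declaring the residual to be an external force, see \cite{Sta} and, for the planar case, Filippas and Tersenov \cite{FT}. Such forces are singular, however. For a body driven by gravity in a compressible non-Newtonian fluid, Ne\v{c}asov\'a and Oschmann \cite{NO} obtained collisions of given weak solutions. Their result requires $p<3$ and a tip of class $\rC^{1,\alpha}$ with $\alpha<\frac{3-p}{2p-1}$. To the best of our knowledge, no collision of smooth bodies in an incompressible fluid under bounded forces was known for any $p>2$.

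Our purpose is to close the gap $2<p<4$. For each $p\in[2,4)$ we construct a smooth container and finitely many smooth bodies which collide in the absence of external forces, starting from smooth and arbitrarily small velocities. For Smagorinsky's model \cite{Sma}, where $p=3$, four bodies suffice. For $2<p<4$ we also obtain collisions of bodies released from rest under gravity.

Let us describe the main ideas. Two spherical caps facing each other act as a hinge. They can spin about their common normal with bounded dissipation. On the other hand, if they are offset sideways by $s$ and would touch for $s=0$, then changing the offset dissipates energy at a rate of order $|s'|^p|s|^{4-2p}$. For $p\ge5/2$ this rate is not integrable along a passage through $s=0$ at non-zero speed. We overcome this by joining several bodies through such hinges to a linkage which is an infinitesimal mechanism of high order. When its driving angle $\theta$ tends to zero, the offsets have to change only like $\theta^k$. The dissipation is then of order $|\theta|^{k(4-p)-p}$, which is bounded for large $k$ precisely if $p<4$. Consequently, the fluid cannot prevent $\theta$ from changing sign. A degree argument shows that, for some initial position, this change of sign is impossible without contact.

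Our test functions interpolate stream functions across a gap, a technique used in \cite{Hil,HT10,GH}, and the contact in a single hinge is of the grazing type found in \cite{HT10}. Linkages with highly singular configuration spaces are well known, see Kapovich and Millson \cite{KM} as well as Gortler, Holmes-Cerfon and Theran \cite{GHT}. We need in addition that every hinge is under stress, and we give a direct construction. To construct solutions, we pass to a fixed domain by the transform of Inoue and Wakimoto \cite{IW}, as in \cite{GGH}. We remove the coupling condition on the interface by subtracting an extension of the rigid velocities, compare the decoupling used by Binz, Brandt and Hieber \cite[Section~5.2]{BBH}.

The plan of the paper is the following. Section~\ref{sec:main} introduces the model and states the main results. The linkages and the bodies are constructed in Section~\ref{sec:link}. Section~\ref{sec:trans} contains the estimates in the gaps and the coordinate transform, and Section~\ref{sec:aux} collects the tools for passing to the limit. In Section~\ref{sec:proof} we carry out the shooting argument and prove the main results.

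\section{Rigid bodies in a shear-thickening fluid and main results}\label{sec:main}

\subsection{The fluid model}
We write $Du=\frac12(\nabla u+(\nabla u)^{\mathrm T})$ and denote the norm of $\rL^m$ with respect to the space variable by $\|\cdot\|_m$. The viscous stress is $S(Du)$, where $S$ satisfies the following conditions for some $p\ge2$.

\begin{asu}\label{asu:S}
The map $S\colon\R^{3\times3}_{\mathrm{sym}}\to\R^{3\times3}_{\mathrm{sym}}$ is locally Lipschitz continuous, $S(0)=0$, and there are $c_0,c_1>0$ such that
\begin{enumerate}[(S1)]
\item $(S(D)-S(D')):(D-D')>0$ for $D\ne D'$,
\item $S(D):D\ge c_0|D|^p$ and $|S(D)|\le c_1(1+|D|)^{p-1}$,
\item $S(ODO^{\mathrm T})=OS(D)O^{\mathrm T}$ for all orthogonal matrices $O$.
\end{enumerate}
\end{asu}

Examples are $S(D)=(\mu_0+\mu_1|D|^{p-2})D$ and $S(D)=(\mu_0+\mu_1|D|^2)^{(p-2)/2}D$ with $\mu_0\ge0$ and $\mu_1>0$. The first one with $p=3$ is Smagorinsky's law.

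\subsection{The interaction problem}
Let $\Omega\subset\R^3$ be a bounded smooth domain, and let $\cB_1,\dots,\cB_N$ be closures of bounded smooth domains. A configuration is a tuple $q=(q_1,\dots,q_N)$ of orientation-preserving isometries of $\R^3$. We put $\cB_i(q)=q_i(\cB_i)$, regard $\cB_0(q)=\cB_0=\R^3\setminus\Omega$ as a solid at rest, and set
\[
\cF(q)=\R^3\setminus\bigcup_{i=0}^N\cB_i(q),\qquad d(q)=\min_{0\le i<j\le N}\dist(\cB_i(q),\cB_j(q)).
\]
The density $\rho=\rho_q$ equals a constant $\rho_F>0$ in $\cF(q)$ and a constant $\rho_i>0$ in $\cB_i(q)$, $i\ge1$. Let $v_i=\partial_tq_i\circ q_i^{-1}$ be the velocity of the $i$-th body, $v_0=0$, and let $g\in\R^3$ be the constant acceleration of gravity. The motion is governed by
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
\rho_F(\partial_tu+u\cdot\nabla u)&=\Div S(Du)-\nabla\pi+\rho_Fg,\quad \Div u=0&&\text{in }\cF(q(t)),\\
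u&=v_i&&\text{on }\partial\cB_i(q(t)),\ i\ge0,\\
\frac{\rd}{\rd t}\int_{\cB_i(q)}\rho_iv_i&=\int_{\partial\cB_i(q)}(S(Du)-\pi I)n+\int_{\cB_i(q)}\rho_ig,&&i\ge1,\\
\frac{\rd}{\rd t}\int_{\cB_i(q)}\rho_ix\times v_i&=\int_{\partial\cB_i(q)}x\times(S(Du)-\pi I)n+\int_{\cB_i(q)}\rho_ix\times g,&&i\ge1,
\end{aligned}
\right.
\end{equation}
where the normal $n$ points into the fluid. We extend $u$ by $v_i$ to $\cB_i(q)$. The velocity then lies in
\[
\rH(q)=\{u\in\rL^2(\R^3;\R^3):\Div u=0,\ u=0\text{ on }\cB_0,\ u\text{ is a rigid velocity field on each }\cB_i(q)\}.
\]
Given a path $q(\cdot)$, a \emph{test function} is a Lipschitz continuous field $\varphi(t,x)$ with $\varphi(t)\in\rH(q(t))$ for all $t$. The kinetic energy is $E(t)=\frac12\int_\Omega\rho|u|^2(t)$.

\begin{defn}\label{def:weak}
Let $d(\qin)>0$, $\uin\in\rH(\qin)$ and $0<T_*<\infty$. A pair $(q,u)$ is a \emph{weak solution} of \eqref{eq:system} on $[0,T_*)$ with initial data $(\qin,\uin)$ if the following holds.
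\begin{enumerate}[(i)]
\item $q$ is Lipschitz continuous on $[0,T_*]$, $q(0)=\qin$, and $d(q(t))>0$ for $t<T_*$.
\item $u\in\rL^\infty(0,T_*;\rL^2)\cap\rL^p(0,T_*;\rW^{1,p}_0(\Omega))$ is weakly continuous in $\rL^2$ on $[0,T_*)$, $u(0)=\uin$, $u(t)\in\rH(q(t))$, and $u(t)=v_i(t)$ on $\cB_i(q(t))$ for almost all $t$.
\item For all $t<T_*$ and all test functions $\varphi$ on $[0,t]$,
\begin{equation}\label{eq:weak}
\Big[\int_\Omega\rho u\cdot\varphi\Big]_0^t=\int_0^t\!\int_\Omega\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-S(Du):D\varphi+\rho g\cdot\varphi .
\end{equation}
\item For $t_0=0$ and for almost all $t_0>0$, and for all $t\in(t_0,T_*)$,
\begin{equation}\label{eq:energy}
E(t)+\int_{t_0}^t\!\int_\Omega S(Du):Du\le E(t_0)+\int_{t_0}^t\!\int_\Omega\rho g\cdot u .
\end{equation}
\end{enumerate}
The solution \emph{ends in a collision} if $d(q(T_*))=0$.
\end{defn}

\subsection{Main results}
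We call $(\Omega,\cB_1,\dots,\cB_N)$ a \emph{smooth geometry} if all boundaries are of class $\rC^\infty$ and $\overline\Omega,\cB_1,\dots,\cB_N$ are diffeomorphic to a closed ball.

\begin{thm}\label{thm:free}
Let $2\le p<4$ and $g=0$. There is a smooth geometry, depending only on $p$, with the following property. For every $S$ satisfying Assumption~\ref{asu:S}, all densities and every $\eta>0$, there exist a configuration $\qin$ with $d(\qin)>0$, a velocity $\uin\in\rH(\qin)\cap\rC_c^\infty(\Omega;\R^3)$ with $\|\uin\|_\infty\le\eta$, and a weak solution of \eqref{eq:system} with these initial data which ends in a collision at a time $T_*\le\eta$. This solution satisfies
\begin{equation}\label{eq:blowup}
\int_0^{T_*}\|\nabla u(t)\|_4\,\rd t=\infty .
\end{equation}
One may take $N=1$ if $p<5/2$, and $N=4$ if $5/2\le p<13/4$.
\end{thm}

\begin{thm}\label{thm:rest}
Let $2<p<4$ and $g\ne0$. There is a smooth geometry with the following property. For every $S$ satisfying Assumption~\ref{asu:S} and all densities $\rho_1=\dots=\rho_N\ne\rho_F$, there exist a configuration $\qin$ with $d(\qin)>0$ and a weak solution of \eqref{eq:system} with initial data $(\qin,0)$ which ends in a collision.
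\end{thm}

For $p\ge4$, properties (i) and (ii) of Definition~\ref{def:weak} already imply $d(q(T_*))>0$, see \cite{Sta,FHN}. Combining this with Theorem~\ref{thm:free}, we obtain the exact threshold.

\begin{cor}
Let $S$ satisfy Assumption~\ref{asu:S} with $p\ge2$. Collisions of weak solutions are excluded in all smooth geometries if and only if $p\ge4$.
\end{cor}

\begin{rmk}
Our bodies are not convex, but near the points of contact all solids are unit balls. The number of bodies in our construction tends to infinity as $p\to4$. We do not claim uniqueness of weak solutions, nor that the collision persists under perturbations of the initial data.
\end{rmk}

\section{Linkages and construction of the bodies}\label{sec:link}

We write $x=(z,x_3)\in\CC\times\R$ and call directions in $\CC\times\{0\}$ horizontal, regardless of the direction of $g$. From now on, only the planar motions
\[
q_i(z,x_3)=(\ee^{\ii\alpha_i}z+a_i,x_3),\qquad q=(a_i,\alpha_i)_{i=1}^N\in(\CC\times\R)^N=\R^{3N},
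\]
are used, and $q_0$ is the identity. They act on $\CC$ in the obvious way.

\subsection{Linkages of high order}
A \emph{linkage} with $N$ links and $M$ hinges is a list of triples $(i_c,j_c,P_c)$, $c=1,\dots,M$, where $P_c\in\CC$ and $i_c\ne j_c$ belong to $\{0,\dots,N\}$. The \emph{offset} of the hinge $c$ is
\[
s_c(q)=q_{j_c}(P_c)-q_{i_c}(P_c)\in\CC,\qquad s=(s_1,\dots,s_M).
\]

\begin{defn}\label{def:order}
A linkage has \emph{order} $k$ if, near $q=0$, there are a smooth real function $\theta$ and smooth nowhere vanishing complex functions $\lambda_c$ such that $\sigma_c:=\lambda_cs_c$ satisfy
\begin{equation}\label{eq:normal}
\sum_{c=1}^M\re\sigma_c=\theta^k,
\end{equation}
and such that the $2M$ functions
\begin{equation}\label{eq:coord}
\theta,\quad\im\sigma_1,\dots,\im\sigma_M,\quad\re\sigma_2,\dots,\re\sigma_M
\end{equation}
have linearly independent differentials at $0$.
\end{defn}

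The linkage with $N=M=1$ and the hinge $(0,1,0)$ has order $1$, with $\sigma_1=s_1=a_1$ and $\theta=\re a_1$. Higher orders are provided by the next result.

\begin{prop}\label{prop:link}
For every $k\ge3$ there is a linkage of order $k$, with $N=4$ if $k=3$. Moreover, $\ker\rd s(0)$ is spanned by a vector $\zeta_*\ne0$, and every smooth function $\theta$ with $\theta(0)=0$ and $\rd\theta(0)\zeta_*\ne0$ can be used in Definition~\ref{def:order}.
\end{prop}

We build these linkages from four-bar mechanisms. A \emph{four-bar} is a quadruple $(P,A,A',P')\in\CC^4$ such that $P\ne P'$, $A\ne A'$, and neither $P$ nor $P'$ lies on the line $AA'$. The segment $AA'$ is its \emph{coupler}. The function
\[
F(\alpha,\alpha')=|P'+\ee^{\ii\alpha'}(A'-P')-P-\ee^{\ii\alpha}(A-P)|^2-|A'-A|^2
\]
vanishes at $(0,0)$, while both of its partial derivatives there are non-zero. Hence $F=0$ defines a germ of a diffeomorphism $\alpha'=f(\alpha)$, the \emph{transfer function}. It is invariant under orientation-preserving similarities. The reversed four-bar $(P',A',A,P)$ has the transfer function $f^{-1}$, and a mirror image has the transfer function $-f(-\alpha)$.

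\begin{lem}\label{lem:ring}
For every $k\ge3$ there are $n\ge2$ and four-bars $(P_l,A_l,A_l',P_{l+1})$, $l\in\mathbb Z/n\mathbb Z$, such that consecutive couplers are not parallel and the transfer functions satisfy
\[
f_n\circ\dots\circ f_1(\alpha)=\alpha+\gamma\alpha^k+O(\alpha^{k+1}),\qquad\gamma\ne0 .
\]
For $k=3$ one may take $n=2$.
\end{lem}

\begin{proof}
For the four-bar $(-\ii,0,1,-1-\ii)$ we compute $F(\alpha,\alpha)=4(1-\cos\alpha)$ and $\partial_{\alpha'}F(0,0)=-2$. Its transfer function is therefore
\[
f(\alpha)=\alpha+\alpha^2+O(\alpha^3).
\]
For the four-bar $(1-\ii,0,1,-2+\ii)$ we have
\[
F(\alpha,-\alpha)=16(\cos\alpha-1)^2+8(\cos\alpha-1)\sin\alpha=-4\alpha^3+O(\alpha^4)
\]
and $\partial_{\alpha'}F(0,0)=2$. Its transfer function is $\hat f(\alpha)=-\alpha+2\alpha^3+O(\alpha^4)$.

For $k=3$ we take the second four-bar together with its mirror image in the perpendicular bisector of $PP'$. The composition of their transfer functions is $\alpha-4\alpha^3+O(\alpha^4)$. The couplers are not parallel, because $A'-A=1$ is neither parallel nor perpendicular to $P'-P=-3+2\ii$.

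For general $k$, suppose that $h(\alpha)=\alpha+r(\alpha)$ with $r(\alpha)=\gamma\alpha^m+O(\alpha^{m+1})$, $m\ge3$ and $\gamma\ne0$. Then
\[
f\circ h-h\circ f=f'r-r\circ f+O(\alpha^{2m})=(2-m)\gamma\alpha^{m+1}+O(\alpha^{m+2}),
\]
so that $(h\circ f)^{-1}\circ f\circ h=\alpha+(2-m)\gamma\alpha^{m+1}+O(\alpha^{m+2})$. Starting with $h=\hat f\circ\hat f=\alpha-4\alpha^3+O(\alpha^4)$, we obtain by induction a word in $f^{\pm1}$, $\hat f^{\pm1}$ of the form $\alpha+\gamma\alpha^k+O(\alpha^{k+1})$ with $\gamma\neq0$. Repeating this word multiplies $\gamma$ by a positive integer, so its length $n$ may be taken arbitrarily large.

We place similar copies of the corresponding four-bars on the sides $P_lP_{l+1}$ of a regular $n$-gon. The angle $\omega_l$ between the $l$-th side and its coupler belongs to a finite set independent of $n$. Two consecutive couplers are parallel only if $2\pi/n+\omega_{l+1}-\omega_l\in\pi\mathbb Z$, and this is impossible for large $n$.
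\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
Take the four-bars of Lemma~\ref{lem:ring}. We use $N=2n$ links, called rockers $R_l$ and couplers $K_l$, and $M=3n$ hinges
\[
(0,R_l,P_l),\qquad(R_l,K_l,A_l),\qquad(R_{l+1},K_l,A_l').
\]
Denote their offsets by $s_l^0$, $s_l^1$, $s_l^2$, and the angle of $R_l$ by $\alpha_l$. The position of $R_l$ is determined by $\alpha_l$ and $s_l^0$. The motion of $K_l$ maps $A_l$ and $A_l'$ to
\[
P_l+s_l^0+\ee^{\ii\alpha_l}(A_l-P_l)+s_l^1\qquad\text{and}\qquad P_{l+1}+s_{l+1}^0+\ee^{\ii\alpha_{l+1}}(A_l'-P_{l+1})+s_l^2 .
\]
These two points determine the position of $K_l$, and their distance is $|A_l'-A_l|$. By the implicit function theorem, $\alpha_{l+1}$ is thus a smooth function of $\alpha_l$ and $s$. It equals $f_l(\alpha_l)$ for $s=0$, and its differential with respect to $s$ at the origin is a non-zero real multiple of
\[
\ell_l(s)=\re\big(\overline{t_l}\,(s_{l+1}^0+s_l^2-s_l^0-s_l^1)\big),\qquad t_l=A_l'-A_l .
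\]
In particular, $q$ is a smooth function of $(\alpha_1,s)$, so $q\mapsto(\alpha_1,s)$ is an immersion near $0$.

Going once around the ring, we find that $\alpha_1=\Theta(\alpha_1,s)$ for all small $q$, where $\Theta$ is smooth and
\[
\Theta(\alpha,0)=\alpha+e(\alpha)\alpha^k,\quad e(0)\ne0,\qquad \rd_s\Theta(0,0)=\sum_l\gamma_l\ell_l,\quad\gamma_l\in\R\setminus\{0\}.
\]
The gradients of $\Theta$ at the origin with respect to $s_l^0$, $s_l^1$ and $s_l^2$ are $\gamma_{l-1}t_{l-1}-\gamma_lt_l$, $-\gamma_lt_l$ and $\gamma_lt_l$. None of them vanishes, since $t_{l-1}$ and $t_l$ are not parallel. Taylor's formula for $\Theta(\alpha_1,s)-\Theta(\alpha_1,0)$ now yields
\begin{equation}\label{eq:prenormal}
\alpha_1^k=\sum_c\re(\lambda_c^0s_c)
\end{equation}
with smooth functions $\lambda_c^0$ satisfying $\lambda_c^0(0)\ne0$. Differentiating at $0$, we see that $\rd s(0)\colon\R^{6n}\to\R^{6n}$ is not onto. As $(\alpha_1,s)$ is an immersion, the kernel is a line $\R\zeta_*$, and $\rd\alpha_1(0)\zeta_*\ne0$.

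Let $\theta(0)=0$ and $\rd\theta(0)\zeta_*\ne0$. Then $(\theta,s)$ is an immersion as well, so $\alpha_1$ is a smooth function of $(\theta,s)$. Thus $\alpha_1=e_1(\theta)\theta+\sum_c\re(\lambda^1_cs_c)$ with smooth coefficients and $e_1(0)\ne0$. Taking the $k$-th power gives $\alpha_1^k=e_1(\theta)^k\theta^k+\sum_c\re(\lambda_c^2s_c)$ with $\lambda_c^2(0)=0$. By \eqref{eq:prenormal}, identity \eqref{eq:normal} holds with $\lambda_c=e_1(\theta)^{-k}(\lambda_c^0-\lambda_c^2)$. Finally, $(\theta,\sigma)$ is an immersion and $\sum_c\rd\re\sigma_c(0)=0$. Hence the $2M=3N$ functions \eqref{eq:coord} have independent differentials at $0$.
\end{proof}

\subsection{From linkages to rigid bodies}
Let $J(z,x_3)=(z,-x_3)$, and put $H_c=6c$ and $x_c=(P_c,H_c)$.

\begin{lem}\label{lem:geom}
For every linkage there is a smooth geometry such that
\begin{enumerate}[(i)]
\item $\cB_0,\dots,\cB_N$ are invariant under $J$ and pairwise disjoint except for the points $x_c$ and $Jx_c$,
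\item near $x_c$, the only solids are $\cB_{i_c}$ and $\cB_{j_c}$, and they coincide there with the closed unit balls centered at $(P_c,H_c-1)$ and $(P_c,H_c+1)$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
The $2M$ balls in (ii) lie in $\{x_3\ge4\}$ and meet only at the points $x_c$. Choose $N$ further disjoint closed unit balls with centers in $\{x_3=0\}$, one hub for each body, and a large ball $\Omega_0$ about the origin which contains all these balls in its interior. Join each ball in (ii) by a smooth arc in $\{x_3>0\}$ to the hub of its body, or to $\partial\Omega_0$ if its index is $0$. Since we are in three dimensions, the arcs can be chosen embedded, pairwise disjoint and away from the points $x_c$, meeting the balls and $\partial\Omega_0$ only at their endpoints and transversally. Thicken the arcs to thin tubes, smooth the edges, and reflect by $J$. Each body is a tree of balls and tubes, hence diffeomorphic to a ball. The same holds for $\overline\Omega$, which is obtained by pushing fingers into $\overline{\Omega_0}$.
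\end{proof}

We fix a linkage of order $k$ and a geometry as in Lemma~\ref{lem:geom}. Let $U\subset\R^{3N}$ be a closed ball about $0$, which will be decreased finitely many times. For $q\in U$, solids can only touch near the points $x_c$ and $Jx_c$, and the two balls at $x_c$ have the distance $(4+|s_c(q)|^2)^{1/2}-2$. Therefore
\[
U_0:=\{q\in U:d(q)>0\}=\{q\in U:s_c(q)\ne0\text{ for all }c\}.
\]
Unless stated otherwise, constants $C$ are uniform on $U_0$.

\section{Extension of rigid velocities and coordinate transform}\label{sec:trans}

Let $\Hs(q)$ be the space of all $u\in\rH(q)$ which are \emph{symmetric}, i.e., $u(Jx)=Ju(x)$. A symmetric rigid velocity field is planar. Hence every $u\in\Hs(q)$ determines a vector $R_qu=\zeta=(\xi_i,\omega_i)_{i=1}^N\in\R^{3N}$ such that
\[
u=v_i(z):=\xi_i+\ii\omega_i(z-a_i)\quad\text{on }\cB_i(q),\qquad\text{and}\qquad|R_qu|\le C\|u\|_2 .
\]
The condition that the bodies move with the velocity $u$ reads $q'=R_qu$.

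\subsection{Estimates in the gaps}
Put $z_c=q_{i_c}(P_c)$ and $h(z)=1-(1-|z|^2)^{1/2}$. Near $x_c$, the fluid fills the gap
\begin{equation}\label{eq:gap}
-h(z-z_c)<x_3-H_c<h(z-z_c-s_c).
\end{equation}
Its height $G=h(z-z_c)+h(z-z_c-s_c)$ is comparable to $r^2$, where
\[
r=(|z-z_c|^2+|s_c|^2)^{1/2}.
\]
Since $\rd s_c(q)\zeta=v_{j_c}(z_c+s_c)-v_{i_c}(z_c)$, we have
\begin{equation}\label{eq:relvel}
|v_{j_c}(z)-v_{i_c}(z)-\rd s_c(q)\zeta|\le Cr|\zeta|.
\end{equation}
We abbreviate $a(m)=2-4/m$. The first estimate is a tangential counterpart of Starovoitov's inequality \cite{Sta}.

\begin{lem}\label{lem:kin}
Let $2\le m\le4$, $q\in U_0$ and $u\in\Hs(q)\cap\rW^{1,m}_0(\Omega)$. Then
\[
|\rd s_c(q)R_qu|\le C|s_c|^{a(m)}\|\nabla u\|_m .
\]
\end{lem}

\begin{proof}
Let $\zeta=R_qu$. For almost all $z$ with $|z-z_c|<|s_c|$, estimate \eqref{eq:relvel} gives
\[
|\rd s_c(q)\zeta|\le\int|\partial_3u(z,x_3)|\,\rd x_3+C|s_c||\zeta|,
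\]
where the integral extends over \eqref{eq:gap}. We average over this disk. The corresponding part of the gap has volume at most $C|s_c|^4$, so by H\"older's inequality the mean of the integral is at most $C|s_c|^{-2}|s_c|^{4-4/m}\|\nabla u\|_m$. It remains to use $|\zeta|\le C\|\nabla u\|_m$ and $a(m)\le1$.
\end{proof}

The next result provides an extension with the matching bound.

\begin{prop}\label{prop:lift}
There are fields $W(q,\zeta)\in\Hs(q)\cap\rC_c^\infty(\Omega;\R^3)$, linear in $\zeta\in\R^{3N}$ and smooth in $(q,x)\in U_0\times\R^3$, such that $R_qW(q,\zeta)=\zeta$ and
\begin{align}
\|W(q,\zeta)\|_\infty+\|\partial_qW(q,\zeta)\|_2&\le C|\zeta|,\label{eq:W1}\\
\|\nabla W(q,\zeta)\|_m&\le C_m\Big(|\zeta|+\sum_c|s_c|^{-a(m)}|\rd s_c(q)\zeta|\Big),\qquad2<m<4.\label{eq:W2}
\end{align}
\end{prop}

\begin{proof}
We take $W=\nabla^\perp\Psi=(-\partial_2\Psi,\partial_1\Psi,0)$ with $\Psi$ even in $x_3$. Such a field is solenoidal and symmetric. All cut-off functions below are even in $x_3$ and are described for $x_3>0$.

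\emph{Step 1: Construction.} Let $\psi_i(z)$ be the quadratic polynomial with $\nabla^\perp\psi_i=v_i$ and $\psi_i(0)=0$, and set $\gamma_c=(\psi_{j_c}-\psi_{i_c})(z_c)$. For a small $r_0>0$, choose $\eta_c(x)=\eta'_c(z)\eta''_c(x_3)$ as follows. The factor $\eta_c'$ equals $1$ for $|z-P_c|\le r_0$ and vanishes for $|z-P_c|\ge2r_0$. The factor $\eta_c''$ equals $1$ near $H_c$ and is supported in $|x_3-H_c|<r_0^2/8$. At these heights, the upper ball is contained in $|z-z_c-s_c|\le r_0/2$. Thus, for $U$ small, $\nabla^\perp\eta_c=0$ near $\cB_{j_c}(q)$, and
\[
\tilde\psi_i=\psi_i-\sum_{c:\,j_c=i}\gamma_c\eta_c
\]
still satisfies $\nabla^\perp\tilde\psi_i=v_i$ near $\cB_i(q)$.

Let $\vartheta_c$ be a cut-off function which equals $1$ near $x_c$ and is supported in the interior of $\{\eta_c=1\}$, and let $\vartheta=\sum_c\vartheta_c$. The sets $\cB_l\cap\supp(1-\vartheta)$ have positive distances from each other. Hence there are smooth functions $\kappa_0,\dots,\kappa_N$ with $\kappa_i=\delta_{il}$ near the $l$-th of these sets. Finally, let $\chi\in\rC^\infty(\R)$ vanish on $(-\infty,\frac13]$ and equal $1$ on $[\frac23,\infty)$. On $\supp\vartheta_c$ we put
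\[
\chi_c=\chi(\tau),\qquad\tau=\frac{x_3-H_c+h(z-z_c)}{G},
\]
and we define
\[
\Psi=(1-\vartheta)\sum_{i=0}^N\kappa_i\tilde\psi_i+\sum_c\vartheta_c\big((1-\chi_c)\tilde\psi_{i_c}+\chi_c\tilde\psi_{j_c}\big).
\]
For $U$ small, $\Psi=\tilde\psi_l$ in a neighborhood of $\cB_l(q)$, so $W=v_l$ there, for $l=0,\dots,N$.

\emph{Step 2: Estimates.} Up to a function which is smooth on $U\times\R^3$ and linear in $\zeta$, we have
\[
\Psi=\sum_c\vartheta_c\chi_c\phi_c,\qquad\phi_c=\psi_{j_c}-\psi_{i_c}-\gamma_c .
\]
Outside the gap, $\chi_c$ is locally constant. So it suffices to estimate $W_c=\nabla^\perp(\vartheta_c\chi_c\phi_c)$ on $\{0<\tau<1\}$. Let $\partial$ stand for any derivative with respect to $z$ or $q$. Applied to the numerator or the denominator of $\tau$, one such derivative gives $O(r)$ and two give $O(1)$. Hence
\[
|\partial\chi_c|\le Cr^{-1},\qquad|\partial^2\chi_c|+|\partial_3\chi_c|\le Cr^{-2},\qquad|\partial\partial_3\chi_c|\le Cr^{-3}.
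\]
Put $\Lambda=|\rd s_c(q)\zeta|+r|\zeta|\le C|\zeta|$. From \eqref{eq:relvel} and $\phi_c(z_c)=0$ we get
\[
|\phi_c|\le Cr\Lambda,\qquad|\nabla\phi_c|\le C\Lambda,\qquad|\nabla^2\phi_c|+|\partial_q\phi_c|+|\partial_q\nabla\phi_c|\le C|\zeta|.
\]
Since $\nabla^\perp$ contains no derivative in $x_3$, it follows that
\[
|W_c|\le C\Lambda,\qquad|\nabla W_c|\le C\Lambda r^{-2},\qquad|\partial_qW_c|\le C|\zeta|r^{-1}.
\]
The height of the gap is at most $Cr^2$, which yields \eqref{eq:W1}. For $2<m<4$ we obtain
\[
\int_{0<\tau<1}|\nabla W_c|^m\le C\int_{|z-z_c|<1}\big(|\rd s_c(q)\zeta|^mr^{2-2m}+|\zeta|^mr^{2-m}\big)\,\rd z\le C_m\big(|\rd s_c(q)\zeta|^m|s_c|^{4-2m}+|\zeta|^m\big),
\]
and this is \eqref{eq:W2}.
\end{proof}

\subsection{The transform to a fixed domain}\label{ssec:frame}
Fix $\bar q\in U_0$. A \emph{frame} for $q\in U_0$ is a smooth volume-preserving diffeomorphism $\Phi$ of $\R^3$ which commutes with $J$ and equals $q_i\circ\bar q_i^{-1}$ on $\cB_i(\bar q)$ for $i=0,\dots,N$. If $q(\cdot)$ is a Lipschitz path in $U_0$ and $\Phi(0)$ is a frame for $q(0)$, then
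\begin{equation}\label{eq:flow}
\partial_t\Phi=b\circ\Phi,\qquad b=W(q,q'),
\end{equation}
defines frames $\Phi(t)$ for $q(t)$. As long as $q$ stays in a compact subset of $U_0$ and $q'$ is bounded, $\Phi$ and $\Phi^{-1}$ are bounded in $\rW^{1,\infty}(0,T;\rC^l(\overline\Omega))$ for every $l$.

Put $\rH=\Hs(\bar q)$ and $\rV=\rH\cap\rW_0^{1,4}(\Omega)$, and let $(\cdot,\cdot)$ be the scalar product of $\rL^2$. The map
\[
\tu\mapsto u=\Phi_*\tu:=(\nabla\Phi\,\tu)\circ\Phi^{-1}
\]
is an isomorphism of $\rH$ onto $\Hs(q)$ which preserves Sobolev regularity. We have $R_q\Phi_*\tu=L(q)\tu$, where $L(q)\colon\rH\to\R^{3N}$ is bounded, linear, smooth in $q$ and independent of the frame. Moreover,
\begin{equation}\label{eq:transformed}
\begin{gathered}
\partial_t(\Phi_*\tu)=\Phi_*\partial_t\tu+u\cdot\nabla b-b\cdot\nabla u,\\
\int_\Omega\rho\,\Phi_*\tu\cdot\Phi_*e=(\cM\tu,e),\qquad\cM=\rho_{\bar q}(\nabla\Phi)^{\mathrm T}\nabla\Phi .
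\end{gathered}
\end{equation}

For $\tu\in\rH$, the field $\tu-W(\bar q,R_{\bar q}\tu)$ is solenoidal and vanishes outside the smooth bounded set $\cF(\bar q)$. It can therefore be approximated in $\rL^2$ by symmetric solenoidal fields in $\rC_c^\infty(\cF(\bar q))$, and in $\rW^{1,4}$ if $\tu\in\rV$. Consequently, there are linearly independent fields $e_1,e_2,\ldots\in\rH\cap\rC_c^\infty(\Omega)$ whose span is dense both in $\rH$ and in $\rV$.

\section{Auxiliary results}\label{sec:aux}

From now on we assume $Jg=g$. This section provides two lemmas on the weak formulation away from contact, followed by two results from the literature.

\subsection{The weak formulation on the fixed domain}
We call $(q,\Phi,u,\Sigma)$ \emph{admissible} on $[0,T]$ if
\begin{itemize}
\item $q$ is a Lipschitz path in $U_0$, with frames $\Phi$ solving \eqref{eq:flow},
\item $u\in\rL^\infty(0,T;\rL^2)\cap\rL^2(0,T;\rW_0^{1,2})$ is weakly continuous in $\rL^2$, $u(t)\in\Hs(q(t))$ and $q'=R_qu$,
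\item $\Sigma\in\rL^{4/3}((0,T)\times\Omega;\R^{3\times3}_{\mathrm{sym}})$ and $\Sigma(t,Jx)=J\Sigma(t,x)J$.
\end{itemize}
By \eqref{eq:weak}$_\Sigma$ we mean \eqref{eq:weak} for all $t\le T$, with $\Sigma$ in place of $S(Du)$. We write $u=\Phi_*\tu$. In view of \eqref{eq:transformed}, for $\varphi=\Phi_*e$ this identity reads
\begin{equation}\label{eq:fixed}
[(\cM\tu,e)]_0^t=\int_0^t\langle\cG,e\rangle,\qquad
\langle\cG,e\rangle=\int_\Omega\rho u\cdot\big(\varphi\cdot\nabla b+(u-b)\cdot\nabla\varphi\big)-\Sigma:D\varphi+\rho g\cdot\varphi .
\end{equation}
As $u\in\rL^{10/3}((0,T)\times\Omega)$, we have $\cG\in\rL^{4/3}(0,T;\rV')$.

\begin{lem}\label{lem:test}
Let $(q,\Phi,u,\Sigma)$ be admissible, and let \eqref{eq:weak}$_\Sigma$ hold for all $\varphi=\Phi_*e_j$. Then it holds for all test functions. If in addition $u\in\rL^4(0,T;\rW^{1,4})$, then for almost all $t$
\begin{equation}\label{eq:reverse}
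E(t)+\int_0^t\!\int_\Omega\Sigma:Du\ge E(0)+\int_0^t\!\int_\Omega\rho g\cdot u .
\end{equation}
\end{lem}

\begin{proof}
By density, \eqref{eq:fixed} holds for all $e\in\rV$. The product rule and mollification in time give
\[
[(\cM\tu,e)]_0^t=\int_0^t(\cM\tu,\partial_te)+\langle\cG,e\rangle\qquad\text{for }e\in\rL^4(0,t;\rV)\cap\rW^{1,2}(0,t;\rH).
\]
This is \eqref{eq:weak}$_\Sigma$ for all symmetric test functions. Every term in \eqref{eq:weak}$_\Sigma$ is invariant under $\varphi\mapsto J\varphi\circ J$, so an arbitrary test function may be replaced by its symmetric part.

Now let $\tu\in\rL^4(0,T;\rV)$, and denote mollification in time by an index $\eta$. Since $\cM$ is Lipschitz continuous, Friedrichs' commutator lemma yields $\partial_t(\cM\tu_\eta-(\cM\tu)_\eta)\to0$ in $\rL^2_{\mathrm{loc}}(0,T;\rL^2)$. Testing the mollified equation with $\tu_\eta$ and letting $\eta\to0$, we find
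\[
E'=\langle\cG,\tu\rangle-\tfrac12(\partial_t\cM\,\tu,\tu)
\]
in the sense of distributions. Here $\frac12(\partial_t\cM\,\tu,\tu)=\int\rho u\cdot(u\cdot\nabla b)$. Furthermore, $\int\rho(u-b)\cdot\nabla|u|^2=0$, because $u-b$ is solenoidal and vanishes on the solids. Hence $E'=\int(\rho g\cdot u-\Sigma:Du)$. Weak continuity implies $\liminf_{t\to0}E(t)\ge E(0)$, and \eqref{eq:reverse} follows.
\end{proof}

\begin{lem}\label{lem:comp}
Let $(q_n,\Phi_n,u_n,\Sigma_n)$ be admissible on $[0,T]$, where all paths $q_n$ lie in one compact subset of $U_0$. Assume that
\begin{enumerate}[(i)]
\item $u_n$ is bounded in $\rL^\infty(0,T;\rL^2)\cap\rL^2(0,T;\rW^{1,2})$, and $\Sigma_n$ is bounded in $\rL^{4/3}$,
\item $\Phi_n(0)$ converges in every $\rC^l(\overline\Omega)$,
\item for each $j$ and all large $n$, \eqref{eq:weak}$_{\Sigma_n}$ holds with $\varphi=(\Phi_n)_*e_j$.
\end{enumerate}
Then, along a subsequence, $q_n\to q$ uniformly, $\Sigma_n\rightharpoonup\Sigma$ in $\rL^{4/3}$, $u_n\to u$ in $\rL^2((0,T)\times\Omega)$, and $u_n(t)\rightharpoonup u(t)$ in $\rL^2$ for every $t$. Moreover, $E(t)\le\liminf E_n(t)$ for every $t$, and $E_n(t)\to E(t)$ for almost every $t$. The limit is admissible and satisfies \eqref{eq:weak}$_\Sigma$ for all test functions.
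\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem we may assume that $q_n\to q$ uniformly and $\Phi_n\to\Phi$ in $\rC([0,T];\rC^l(\overline\Omega))$ for all $l$. Let $\mathbb P$ be the orthogonal projection onto $\rH$. The operators $\mathbb P\cM_n(t)$ on $\rH$ are uniformly positive definite and converge to $\mathbb P\cM(t)$ in norm, uniformly in $t$. By \eqref{eq:fixed}, the functions $(\cM_n\tu_n,e_j)$ are equicontinuous for each $j$. A diagonal argument thus gives a weakly continuous $\tu$ with $\tu_n(t)\rightharpoonup\tu(t)$ in $\rH$ for all $t$.

The embedding $\rH\cap\rW^{1,2}\hookrightarrow\rH$ is compact. So for every $\eta>0$ there are $j_\eta$ and $C_\eta$ such that
\[
\|e\|_2^2\le\eta\|\nabla e\|_2^2+C_\eta\sum_{j\le j_\eta}(e,e_j)^2,\qquad e\in\rH\cap\rW^{1,2}.
\]
By dominated convergence, $\tu_n\to\tu$ in $\rL^2(0,T;\rH)$. The assertions on $u_n$ and on $E_n=\frac12(\cM_n\tu_n,\tu_n)$ follow. Also $q_n'=L(q_n)\tu_n$ converges pointwise and boundedly to $L(q)\tu$. Thus $q'=R_qu$, the fields $b_n$ converge to $b$ in $\rL^2(0,T;\rC^l(\overline\Omega))$, and $\Phi$ solves \eqref{eq:flow}. Since $\rho_{q_n}\to\rho_q$ boundedly almost everywhere, we can pass to the limit in \eqref{eq:fixed} for $e=e_j$. Lemma~\ref{lem:test} completes the proof.
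\end{proof}

\subsection{Lipschitz truncation and the Poincar\'e--Miranda theorem}
The following consequence of the solenoidal Lipschitz truncation is due to Breit, Diening and Schwarzacher \cite[Theorem~2.2 and Corollary~2.4]{BDS}. Multiples of a cylinder are understood to be concentric.

\begin{prop}\label{prop:BDS}
Let $Q\subset\R\times\R^3$ be the product of a bounded interval and a ball, let $p\ge2$ and $1<m<p'$. Let $f_n$ be solenoidal fields which are bounded in $\rL^\infty_t\rL^m_x(Q)$ and tend to zero weakly in $\rL^p_t\rW^{1,p}_x(Q)$ and strongly in $\rL^m(Q)$. Assume that $\partial_tf_n=\Div(G_n^1+G_n^2)$ holds when tested with solenoidal fields in $\rC_c^\infty(Q)$, where $G_n^1\rightharpoonup0$ in $\rL^{p'}(Q)$ and $G_n^2\to0$ in $\rL^m(Q)$. Let $\xi\in\rC_c^\infty(\frac16Q;[0,1])$ be equal to $1$ on $\frac18Q$. Then there are sets $O_{n,l}$ such that, for all large $l$ and every $K\in\rL^{p'}(Q)$,
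\[
\limsup_{n\to\infty}|O_{n,l}|\le C2^{-l},\qquad\limsup_{n\to\infty}\Big|\int_{Q\setminus O_{n,l}}\xi\,(G_n^1+K):\nabla f_n\Big|\le C2^{-l/p},
\]
with $C$ independent of $l$.
\end{prop}

We also use the Poincar\'e--Miranda theorem \cite{Mir}.

\begin{prop}\label{prop:PM}
Let $F\colon[-\delta,\delta]^M\to\R^M$ be continuous, and suppose that $\pm F_c(y)>0$ whenever $y_c=\pm\delta$, for $c=1,\dots,M$. Then $F$ has a zero.
\end{prop}

\section{Proof of the main results}\label{sec:proof}

The proof combines two statements which are incompatible in the absence of contact. In Section~\ref{ssec:shoot} we find a weak solution which starts at a small positive value of $\theta$ and which either collides or still satisfies $\theta\ge0$ at a given time $T$. In Section~\ref{ssec:test} we construct a test function which decreases $\theta$ at unit rate. We use it in Sections~\ref{ssec:free} and~\ref{ssec:rest} to show that, without a collision, $\theta$ is negative at time $T$.

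Throughout, $k$ is \emph{odd}, and $N=M=1$ if $k=1$. For $k\ge3$, the functions \eqref{eq:coord} are coordinates on $U$. For $k=1$ we add the coordinate $\alpha_1$.

\subsection{The shooting argument}\label{ssec:shoot}
With $\mu_c=|\sigma_c|^2/|\sigma|^2$, we define a smooth bounded vector field $X$ on $U_0$ by
\begin{equation}\label{eq:X}
X\theta=-1,\qquad X\sigma_c=-k\theta^{k-1}\mu_c\quad(c=1,\dots,M),
\end{equation}
and by $X\alpha_1=0$ if $k=1$. The equation for $\re\sigma_1$ follows from the others, in view of \eqref{eq:normal} and $\sum_c\mu_c=1$.

For $0<\theta_0\le\delta$ and $y\in Y=[-\delta,\delta]^M$, let $q^y$ be the configuration with
\[
\theta=\theta_0,\qquad\sigma_c=\frac{\theta_0^k}{M}+\ii y_c\quad(c=1,\dots,M),
\]
and with $\alpha_1=0$ if $k=1$. We fix $\delta\in(0,1]$ so small that all these points exist and lie in $\frac12U$. They belong to $U_0$, since $\re\sigma_c>0$. For $0\le\nu\le1$ we put
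\[
u^y=\nu W(q^y,X(q^y)).
\]

\begin{prop}\label{prop:shoot}
Let $2\le p<4$. There are $T_0\in(0,\delta]$ and $C>0$ such that the following holds for all $T\in(0,T_0]$, $\theta_0\in(0,\delta]$ and $\nu\in[0,1]$. There exist $y\in Y$, $T_*\in(0,T]$ and a weak solution on $[0,T_*)$ with initial data $(q^y,u^y)$ such that $q(t)\in U$, $u(t)\in\Hs(q(t))$,
\begin{equation}\label{eq:L2}
\|u(t)\|_2\le C(\nu+|g|t),
\end{equation}
and such that either the solution ends in a collision, or $T_*=T$ and $\theta(q(T))\ge0$.
\end{prop}

\begin{proof}
We take the configuration $q^y$ with $y=0$ as reference configuration $\bar q$. Solving \eqref{eq:flow} along the path $[0,1]\ni\tau\mapsto q^{\tau y}$, starting from the identity, we obtain frames $\Phi^y$ for $q^y$ which depend smoothly on $y$.

\emph{Step 1: Approximate solutions.} Let $\eps\in(0,1]$, $S_\eps(D)=S(D)+\eps|D|^2D$ and $\rH_n=\operatorname{span}\{e_1,\dots,e_n\}$. We look for $q$, $\Phi$ and $u=\Phi_*\tu$ with $\tu(t)\in\rH_n$ which satisfy $q'=L(q)\tu$, equation \eqref{eq:flow} and
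\begin{equation}\label{eq:galerkin}
\int_\Omega\rho(\partial_tu+u\cdot\nabla u-g)\cdot\Phi_*e_j+S_\eps(Du):D(\Phi_*e_j)=0,\qquad j=1,\dots,n.
\end{equation}
The initial values are $q^y$, $\Phi^y$ and the projection of $u^y$ onto $\Phi^y_*\rH_n$ which is orthogonal in $\rL^2(\rho_{q^y}\,\rd x)$.

By \eqref{eq:transformed} and the substitution $x=\Phi(t,\bar x)$, this is an ordinary differential equation for $(q,\Phi,\tu)$ in the open subset of $\R^{3N}\times\rC^2(\overline\Omega;\R^3)\times\rH_n$ on which $q$ is an interior point of $U_0$ and $\det\nabla\Phi>0$. Its mass matrix $(\cM e_i,e_j)$ is positive definite, and its right-hand side is locally Lipschitz continuous. Hence there is a unique maximal solution, and it depends continuously on $y$.

The density is transported by the solenoidal field $u$. So \eqref{eq:galerkin} implies \eqref{eq:weak} with the stress $S_\eps$ for $\varphi=\Phi_*e_j$, $j\le n$, as well as
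\begin{equation}\label{eq:galenergy}
E'+\int_\Omega S_\eps(Du):Du=\int_\Omega\rho g\cdot u .
\end{equation}
By \eqref{eq:W1} we have $E(0)\le C\nu^2$. This yields \eqref{eq:L2}, and $|q'|\le C_0$ for $t\le1$, with constants independent of $\eps,n,y,\theta_0,\nu$. We choose $T_0\le\delta$ so small that, on $[0,T_0]$, every path starting in $\frac12U$ with speed at most $C_0$ remains in $\frac34U$ and changes each $\im\sigma_c$ by less than $\delta$. By \eqref{eq:galenergy} and Korn's inequality,
\begin{equation}\label{eq:bounds}
\int_0^t\|\nabla u\|_p^p+\eps\|\nabla u\|_4^4\le C,\qquad t\le T_0 .
\end{equation}
Lemma~\ref{lem:kin} with $m=4$ gives $|s_c'|\le C|s_c|\,\|\nabla u\|_4$. Together with \eqref{eq:bounds}, this confines $q$ to a compact subset of $U_0$ which is independent of $n$ and $y$. Hence $\Phi$, $\Phi^{-1}$ and $\tu$ stay bounded, and the solution exists on $[0,T]$.

\emph{Step 2: Choice of $y$.} Fix $\eps$ and $n$. Along the approximate solutions, $\sigma_c$ is a continuous function of $(t,y)\in[0,T]\times Y$ without zeros. It has a continuous argument $F_c(t,y)$ with $|F_c(0,y)|<\pi/2$. If $y_c=\pm\delta$, then $\pm\im\sigma_c>0$ on $[0,T]$ by the choice of $T_0$, and therefore $\pm F_c(T,y)\in(0,\pi)$. Proposition~\ref{prop:PM} provides $y_{\eps,n}\in Y$ with $F_c(T,y_{\eps,n})=0$ for all $c$. For the corresponding solution $(q_{\eps,n},u_{\eps,n})$, all $\sigma_c$ are real and positive at time $T$. Since $k$ is odd, \eqref{eq:normal} implies
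\begin{equation}\label{eq:positive}
\theta(q_{\eps,n}(T))>0 .
\end{equation}

\emph{Step 3: The limit $n\to\infty$.} Along a subsequence, $y_{\eps,n}\to y_\eps$, and then $u_{\eps,n}(0)\to u^{y_\eps}$ in $\rL^2$ by the density of $\bigcup_n\rH_n$. We apply Lemma~\ref{lem:comp} with $\Sigma_n=S_\eps(Du_{\eps,n})$. The limit $(q_\eps,\Phi_\eps,u_\eps,\Sigma_\eps)$ satisfies \eqref{eq:L2} and \eqref{eq:bounds}. From \eqref{eq:galenergy} and \eqref{eq:reverse} we infer, for almost all $t$, that
\[
\limsup_{n\to\infty}\int_0^t\!\int_\Omega S_\eps(Du_{\eps,n}):Du_{\eps,n}\le E_\eps(0)-E_\eps(t)+\int_0^t\!\int_\Omega\rho g\cdot u_\eps\le\int_0^t\!\int_\Omega\Sigma_\eps:Du_\eps .
\]
Minty's argument in $\rL^4$ gives $\Sigma_\eps=S_\eps(Du_\eps)$. Monotonicity then shows that the dissipation over any time interval is lower semicontinuous along the sequence. Thus $(q_\eps,u_\eps)$ satisfies \eqref{eq:weak} and \eqref{eq:energy} on $[0,T]$ with the stress $S_\eps$, and $\theta(q_\eps(T))\ge0$ by \eqref{eq:positive}.

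\emph{Step 4: The limit $\eps\to0$.} Along a sequence $\eps\to0$, we have $y_\eps\to y$ and $q_\eps\to q$ uniformly on $[0,T]$. The limit is a Lipschitz path in $U$ with $q(0)=q^y\in U_0$ and $\theta(q(T))\ge0$. Let $T_*>0$ be the first time at which $d(q)=0$, and let $T_*=T$ if there is no such time.

By \eqref{eq:bounds}, $S(Du_\eps)$ is bounded in $\rL^{p'}$, and $\eps|Du_\eps|^2Du_\eps\to0$ in $\rL^{4/3}$. We apply Lemma~\ref{lem:comp} on the intervals $[0,T']$, $T'<T_*$, and take a diagonal sequence. This gives a limit $u$ satisfying \eqref{eq:L2}, Definition~\ref{def:weak}(ii) and \eqref{eq:weak}$_\Sigma$, where $\Sigma$ is the weak limit of $S(Du_\eps)$ in $\rL^{p'}$.

It remains to show that $\Sigma=S(Du)$. Inside the bodies, both sides vanish. Let $Q$ be a cylinder compactly contained in the space-time fluid region of $q$ before the time $T_*$. For small $\eps$ it also lies in the fluid region of $q_\eps$. By interpolation, $u_\eps\to u$ in $\rL^{8/3}(Q)$. Hence Proposition~\ref{prop:BDS} applies with $m=5/4$, $f_\eps=\rho_F(u_\eps-u)$, $K=\Sigma-S(Du)$ and
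\[
G^1_\eps=S(Du_\eps)-\Sigma,\qquad G^2_\eps=\eps|Du_\eps|^2Du_\eps-\rho_F(u_\eps\otimes u_\eps-u\otimes u).
\]
The functions $Z_\eps=(S(Du_\eps)-S(Du)):(Du_\eps-Du)\ge0$ are bounded in $\rL^1$. Using the Cauchy--Schwarz inequality on $O_{\eps,l}$ and on its complement, we get
\[
\limsup_{\eps\to0}\int_{\frac18Q}Z_\eps^{1/2}\le C\big(2^{-l/2}+2^{-l/(2p)}\big)
\]
for all large $l$. So $Z_\eps\to0$ almost everywhere in $\frac18Q$ along a subsequence. By (S1), $Du_\eps\to Du$ almost everywhere there, whence $\Sigma=S(Du)$. Finally, \eqref{eq:energy} follows by lower semicontinuity as in Step~3.
\end{proof}

\subsection{Estimates of the test function}\label{ssec:test}
Let $(q,u)$ be the solution from Proposition~\ref{prop:shoot}. We write $\theta(t)=\theta(q(t))$ and set
\[
w(t)=W\big(q(t),X(q(t))\big).
\]
This is a test function on $[0,t]$ for every $t<T_*$, and $u(0)=\nu w(0)$. The constants in the next lemma are independent of $t$, $T$, $\theta_0$, $\nu$ and $y$.

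\begin{lem}\label{lem:w}
We have $\|w\|_\infty\le C$ and, for $2<m<4$,
\begin{equation}\label{eq:gradw}
\|\nabla w\|_m\le C_m\big(1+|\theta|^{k(4-m)/m-1}\big).
\end{equation}
If $k=1$ or $k\,a(p)\ge1$, then for almost all $t$
\begin{equation}\label{eq:dtw}
\|\partial_tw\|_2\le C\|\nabla u\|_p .
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:W1}. Note that $|s_c|$ and $|\sigma_c|$ are comparable, and that \eqref{eq:normal} implies
\begin{equation}\label{eq:loj}
|\theta|^k\le C|\sigma| .
\end{equation}
Since $s_c=\sigma_c/\lambda_c$, definition \eqref{eq:X} gives $|\rd s_c(q)X|\le C(|\theta|^{k-1}\mu_c+|s_c|)$. For $a=a(m)\in(0,1)$ we have $\mu_c|\sigma_c|^{-a}\le|\sigma|^{-a}$. So \eqref{eq:W2} and \eqref{eq:loj} yield
\[
\|\nabla w\|_m\le C_m\big(1+|\theta|^{k-1}|\sigma|^{-a}\big)\le C_m\big(1+|\theta|^{k-1-ka}\big),
\]
which is \eqref{eq:gradw}.

By \eqref{eq:W1}, $\|\partial_tw\|_2\le C(|q'|+|\frac{\rd}{\rd t}X(q)|)$, and $|q'|\le C\|\nabla u\|_p$. If $k=1$, then $\mu_1=1$, so $X$ is smooth on $U$ and \eqref{eq:dtw} follows. If $k\ge3$, Lemma~\ref{lem:kin} gives $|\sigma'|\le C|\sigma|^{a(p)}\|\nabla u\|_p$. As $|\mu_c'|\le C|\sigma'|/|\sigma|$, we obtain from \eqref{eq:loj} that
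\[
\Big|\frac{\rd}{\rd t}X(q)\Big|\le C|q'|+C|\theta|^{k-1}\frac{|\sigma'|}{|\sigma|}\le C\big(1+|\sigma|^{a(p)-1/k}\big)\|\nabla u\|_p .
\]
This proves \eqref{eq:dtw}.
\end{proof}

Inserting $w$ into \eqref{eq:weak}, we get for $t<T_*$
\begin{equation}\label{eq:momentum}
\Big[\int_\Omega\rho u\cdot w\Big]_0^t=\int_0^t\!\int_\Omega\rho g\cdot w+\mathcal R(t),
\end{equation}
where, under the hypothesis of \eqref{eq:dtw},
\begin{equation}\label{eq:remainder}
|\mathcal R(t)|\le C\int_0^t\|u\|_2\|\nabla u\|_p+\|u\|_4^2\|\nabla w\|_2+\|S(Du)\|_{p'}\|\nabla w\|_p .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:free}}\label{ssec:free}
Let $k$ be the smallest odd positive integer with
\begin{equation}\label{eq:k}
k(4-p)>p-1 .
\end{equation}
Thus $k=1$ for $p<5/2$ and $k=3$ for $5/2\le p<13/4$, which gives the stated numbers of bodies. If $k\ge3$, then $p\ge5/2$ and $k\,a(p)\ge6/5$. Hence \eqref{eq:dtw} is available in all cases.

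Fix $\nu\in(0,1]$ so small that $\|u^y\|_\infty\le\eta$ for all $y$ and $\theta_0$. For $T\le\min\{T_0,\eta\}$ we apply Proposition~\ref{prop:shoot} with $\theta_0=\nu T/4$. Suppose that the resulting solution does not end in a collision. Then $T_*=T$ and $\theta(T)\ge0$. We show that this is impossible for small $T$. Below, $o(1)$ denotes quantities which tend to zero as $T\to0$, uniformly in $t$ and $y$. By \eqref{eq:energy},
\begin{equation}\label{eq:apriori}
E(t)\le E(0),\qquad\int_0^T\|\nabla u\|_p^p+\|S(Du)\|_{p'}^{p'}\le C .
\end{equation}

Since $u$ is weakly continuous, $\theta'=\rd\theta(q)R_qu$ is continuous on $[0,T)$, and $\theta'(0)=-\nu$. Let $t_1\in(0,T]$ be maximal such that $\theta'\le-\nu/2$ on $[0,t_1)$. There is $\tau_0\in[0,t_1]$ with $|\theta(t)|\ge\frac\nu2|t-\tau_0|$ on $[0,t_1]$. Therefore
\begin{equation}\label{eq:integrable}
\int_0^{t_1}|\theta(t)|^{\beta}\,\rd t=o(1)\qquad\text{for every }\beta>-1 .
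\end{equation}
For $m=\max\{p,9/4\}$ we have $k(4-m)-m>-1$, by \eqref{eq:k} if $m=p$ and directly if $m=9/4$. Furthermore, \eqref{eq:gradw} with the exponent $9/4$ gives $\|\nabla w\|_2\le C(1+|\theta|^{-2/9})$. It follows from \eqref{eq:gradw} and \eqref{eq:integrable} that
\[
\int_0^{t_1}\|\nabla w\|_p^p+\|\nabla w\|_2^4=o(1).
\]
We insert this and \eqref{eq:apriori} into \eqref{eq:remainder}, and use $\|u\|_4^2\le C\|u\|_2^{1/2}\|\nabla u\|_2^{3/2}$ and H\"older's inequality. This gives $\mathcal R(t)=o(1)$ for $t<t_1$.

Put $I_0=\int\rho|w|^2(0)$. Then $\int\rho|u|^2(t)\le\nu^2I_0$ by \eqref{eq:apriori}, and $\int\rho u\cdot w(t)=\nu I_0+o(1)$ by \eqref{eq:momentum}. Moreover, $\int\rho|w|^2(t)=I_0+o(1)$, because $w$ is bounded, $\|w(t)-w(0)\|_2\le CT^{1/p'}$ by \eqref{eq:dtw}, and $\|\rho(t)-\rho(0)\|_1\le CT$. Altogether,
\[
\int_\Omega\rho|u-\nu w|^2(t)\le\nu^2I_0-2\nu^2I_0+\nu^2I_0+o(1)=o(1),\qquad t<t_1 .
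\]
Consequently,
\[
|\theta'(t)+\nu|=|\rd\theta(q)R_q(u-\nu w)|\le C\|u-\nu w\|_2\le\frac\nu4,\qquad t<t_1,
\]
if $T$ is small enough. By continuity of $\theta'$, this forces $t_1=T$. But then $\theta(T)\le\nu T/4-\nu T/2<0$, a contradiction.

Hence the solution ends in a collision, i.e., $s_c(q(T_*))=0$ for some $c$. Lemma~\ref{lem:kin} with $m=4$ gives $|\frac{\rd}{\rd t}\log|s_c||\le C\|\nabla u\|_4$, and \eqref{eq:blowup} follows. \qed

\subsection{Proof of Theorem~\ref{thm:rest}}\label{ssec:rest}
Since $2<p<4$, we can choose an odd $k\ge3$ with $k(4-p)\ge p$ and $k\,a(p)\ge1$. Take the linkage from Proposition~\ref{prop:link} and the geometry from Lemma~\ref{lem:geom}. Let $v_i^*$ be the rigid velocities associated with $\zeta_*$ at $q=0$. We may assume that the horizontal vector
\[
v^*=\sum_{i=1}^N\int_{\cB_i}v_i^*\,\rd x
\]
is non-zero. Otherwise we attach a small symmetric pair of bumps to some body $\cB_i$, away from the points of contact and at a place where $v_i^*\ne0$. We orient the geometry so that $v^*$ is parallel to $g$. By (S3) we may keep working in the coordinates attached to the geometry, and then $Jg=g$.

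The potential energy
\[
\theta(q)=-(\rho_1-\rho_F)\sum_{i=1}^N\int_{\cB_i}g\cdot(q_i(x)-x)\,\rd x
\]
satisfies $\theta(0)=0$ and $\rd\theta(0)\zeta_*=-(\rho_1-\rho_F)\,g\cdot v^*\ne0$. By Proposition~\ref{prop:link}, we may use it as the function $\theta$ in Definition~\ref{def:order}. Every $\varphi\in\Hs(q)$ has mean value zero, so
\begin{equation}\label{eq:work}
\int_\Omega\rho g\cdot\varphi=-\rd\theta(q)R_q\varphi .
\end{equation}

We apply Proposition~\ref{prop:shoot} with $\nu=0$, and with $T$ and $\theta_0$ to be chosen. Then $\|u(t)\|_2\le Ct$, and \eqref{eq:energy} and \eqref{eq:work} give
\begin{equation}\label{eq:restenergy}
E(t)+\int_0^t\!\int_\Omega S(Du):Du\le\theta_0-\theta(t)\le Ct^2 .
\end{equation}
In particular, $\int_0^t\|\nabla u\|_p^p\le Ct^2$. By the choice of $k$ and \eqref{eq:gradw}, $\|\nabla w\|_p\le C$. Assumption~\ref{asu:S} implies $|S(D)|\le C(|D|+|D|^{p-1})$. Hence \eqref{eq:remainder} yields
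\[
|\mathcal R(t)|\le C\int_0^t\|\nabla u\|_p+\|\nabla u\|_p^2+\|\nabla u\|_p^{p-1}\le C\big(t^{1+1/p}+t^{1+2/p}+t^{2-1/p}\big).
\]
By \eqref{eq:work} and \eqref{eq:X}, $\int\rho g\cdot w=1$. So \eqref{eq:momentum} shows that $\int\rho u\cdot w(t)\ge t/2$ for all $t<T_*$, provided $T\le T_1$, where $T_1\in(0,T_0]$ is independent of $\theta_0$. As $w$ is bounded, there is $c_*>0$, independent of $T$ and $\theta_0$, with $E(t)\ge c_*t^2$. From \eqref{eq:restenergy} we conclude that
\[
\theta(t)\le\theta_0-c_*t^2,\qquad0\le t\le T_* .
\]
Now choose $T\le T_1$ so small that $\theta_0:=c_*T^2/2\le\delta$. Then the alternative $T_*=T$ and $\theta(T)\ge0$ in Proposition~\ref{prop:shoot} is excluded, and the solution ends in a collision. \qed

\end{document}
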